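\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Src}{\mathbb S}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sT}{\mathsf T}
\newcommand{\cA}{\mathcal A}
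\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\He}{\operatorname{He}}
\newcommand{\dd}{\mathrm d}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\TV}{d_{\mathrm{TV}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\tX}{\widetilde X}
\newcommand{\tih}{\widetilde h}

\title{The Computational Threshold for Spiked Wigner Matrices\\ with Non-Gaussian Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A low-rank signal of strength $\lambda$, observed entrywise through noise of
Fisher information $F$, is detected by the top eigenvalue of the
score-transformed matrix when $\lambda F>1$. It is conjectured that no efficient
algorithm succeeds when $\lambda F<1$, although exhaustive search often does.
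For a large class of non-Gaussian noise laws we derive this conjecture, with its
exact constant, from the hardness of non-Gaussian component analysis at a sample
size polynomially below its predicted threshold. The main theorem is an
unconditional polynomial-time reduction that works for every $\lambda F<1$.
It gives hardness of detection and of weak recovery, including the
Kesten--Stigum threshold for the symmetric stochastic block model of edge
density $1/2$ with any fixed number of communities. In rank one we also
determine the smallest error of a polynomial-time test. It is attained by a
linear spectral statistic of the score-transformed matrix plus one entrywise
sum. The reduction plants a whole subspace in a Wigner matrix and cancels the
effect of the unwanted directions with a log-determinant. The lack of
rotational invariance is overcome by a moment completion of the score and a
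contraction estimate for Fisher information.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Model and contribution}

Let $x_1,\dots,x_N\in\R^r$ be independent samples from a prior $\pi$ with mean
zero and identity covariance. Given these, we observe independent variables
\begin{equation}\label{eq:model}
 Y_{ij}\sim P_{s_{ij}},\qquad s_{ij}=\sqrt{\lambda/N}\;x_i\cdot x_j,\qquad i<j,
\end{equation}
where $(P_s)$ is a one-parameter family of laws with score $\ell$ and Fisher
information $F$ at $s=0$. Translates of a fixed density give the spiked Wigner
model. Bernoulli laws give dense stochastic block models. The problem is to
distinguish \eqref{eq:model} from pure noise, or to estimate the signal.

The standard procedure applies a function to each entry and then examines the
spectrum. The best function is the score, which gives the symmetric matrix
\begin{equation}\label{eq:score-matrix}
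 M_{ij}=(NF)^{-1/2}\ell(Y_{ij})\quad(i<j),\qquad M_{ii}=0.
\end{equation}
This matrix has an outlier when
\[
 \omega:=\lambda F
\]
exceeds one \cite{LKZ,PWBM}. For $\omega<1$ its linear spectral statistics (LSS)
still give tests of nontrivial power \cite{ChungLee}. Chan and Lee
\cite{ChanLee}, whose paper is our starting point, recently found the limit law
of the LSS for general rough transforms.

The question behind this line of work is whether the procedure can be beaten.
For some priors it cannot, for statistical reasons \cite{PWBM,CLL,CHL}. For
others, such as sparse vectors or many communities, exhaustive search succeeds
at values $\omega<1$. It is conjectured that no polynomial-time algorithm does,
whatever the noise \cite{DKMZ,LKZ}. An unconditional proof is beyond present
complexity theory, so one looks for a reduction from an established hard problem.

We give such a reduction. Its source is non-Gaussian component analysis (NGCA):
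decide whether $N$ samples in $\R^m$ are standard Gaussian, or have a
non-Gaussian marginal on a hidden subspace of fixed dimension. The hardness
assumption on NGCA involves neither a noise channel nor a sharp constant. Both
$F$ and the threshold $\omega=1$ come out of the proof. We obtain:
\begin{enumerate}[label=(\roman*),leftmargin=2.5em]
\item a reduction from NGCA to \eqref{eq:model} for every $\omega<1$ and every
smooth channel with bounded score, which does not depend on the prior;
\item hardness of strong detection and weak recovery up to $\omega=1$, in
particular for the symmetric block model of density $1/2$; and
\item the exact optimal error of efficient weak detection in rank one, with an
LSS test that attains it.
\end{enumerate}
Statement (i) is unconditional. Statements (ii) and (iii) assume that NGCA is hard.

\subsection{Main result in informal form}

NGCA is believed to require about $m^{3/2}$ samples in polynomial time, and about
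$m^2$ samples if the third moments of the hidden marginal vanish. We prove that,
for any small $\epsilon>0$,
\[
 \text{NGCA is hard with $m^{5/3+\epsilon}$ samples}
 \quad\Longrightarrow\quad
 \text{\eqref{eq:model} is hard for every $\omega<1$.}
\]
If the score is symmetric and has kurtosis at most three, the exponent $5/3$
improves to $7/5$. This class contains logistic, hyperbolic secant, Student,
Cauchy and Bernoulli$(1/2)$ noise. Thus the usual NGCA conjecture settles the
computational threshold for all our channels when the prior is symmetric, and
for all our priors when the channel is in this class.

\subsection{Related works}

\paragraph*{Position of the present result.}
To our knowledge, no earlier reduction reaches the exact threshold for
non-Gaussian additive noise or for the symmetric block model. Such a result
would not follow by converting Gaussian noise entry by entry. Under an entrywise
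kernel the new score is a conditional expectation of the old one, so a constant
fraction of the Fisher information is lost unless the new score is Gaussian. For
Bernoulli$(1/2)$ output at most a fraction $2/\pi$ survives.

\paragraph*{Statistical limits.}
El Alaoui--Krzakala--Jordan \cite{EKJ} found the limit of the likelihood ratio
for Gaussian noise below a threshold that depends on the prior. For non-Gaussian
noise, Chung--Lee--Lee \cite{CLL} treated the Rademacher prior, and
Choo--Han--Lee \cite{CHL} treated priors satisfying a second-moment condition.
Their error formula is the one in our Theorem~\ref{thm:weak}. What is new here
is that it binds efficient tests even where the statistically optimal error
tends to zero.

\paragraph*{Restricted models and efficient weak detection.}
The threshold $\omega=1$ is supported by low-degree lower bounds
\cite{HS,KWB}, which Kunisky \cite{Kun} extended to general channels. For
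Gaussian noise, Moitra--Wein \cite{MW} deduced the optimality of LSS from a
strengthened low-degree conjecture. Nagda--Wein \cite{NW} deduced it from the
assumption that strong detection is hard for all $\omega<1$. They point out that
known reductions do not reach this threshold.

\paragraph*{Average-case reductions.}
Reductions from planted clique and its variants give many computational
thresholds up to logarithmic or subpolynomial factors, also for general noise
\cite{BR,BBH,BB}. Bresler--Harbuzova \cite{BH} reduce sparse spiked covariance
models to Gaussian spiked Wigner models. The construction closest to ours is due
to Bandeira--Kunisky--Wein \cite{BKW}, who hide a subspace containing a planted
vector in an extreme eigenspace of a GOE matrix; see also \cite{BBKMW}. We owe to
them the idea of planting a whole subspace. Their argument uses rotational
invariance, and its output is not a spiked Wigner matrix. Our moment completion
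was suggested by the moment-matched surrogates of \cite{ChanLee}.

\subsection{Organization of the paper}

Section~\ref{sec:model} states the assumptions and Section~\ref{sec:results} the
results. Section~\ref{sec:arch} defines the reduction and outlines its analysis,
and Section~\ref{sec:disc} lists what remains open. Appendix~\ref{app:A}
constructs the completed score and studies the tilted Wigner ensemble.
Appendix~\ref{app:B} contains the main total variation estimate.
Appendix~\ref{app:C} deduces the theorems.

\section{Model and Assumptions}\label{sec:model}

\subsection{Noise channel and prior}

Write $\E_0$ for expectation under $P_0$.

\begin{condition}[Regular channel]\label{cond:channel}
There are bounded functions $\ell,\ell_2$ such that, uniformly in $y$ as $s\to0$,
\[
 \frac{\dd P_s}{\dd P_0}(y)=1+s\ell(y)+s^2\ell_2(y)+O(|s|^3),
 \qquad F:=\E_0\ell^2>0.
\]
\end{condition}

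Necessarily $\E_0\ell=\E_0\ell_2=0$. The \emph{matching order} of the channel is
$k=6$ if
\begin{equation}\label{eq:platy}
 \E_0\ell^3=\E_0\ell^5=0,\qquad \E_0\ell^4\le3F^2,
\end{equation}
and $k=4$ otherwise. Put
\[
 \beta_k:=1-\frac2{k+1},\qquad\text{so that}\quad \beta_4=\frac35,\quad\beta_6=\frac57 .
\]

\begin{remark}[Examples]
Additive noise with a positive density $p$ is regular if $p^{(j)}/p$ is bounded
for $j\le3$. Then $\ell=-p'/p$ and $\ell_2=p''/(2p)$. The logistic, hyperbolic
secant and Student $t_d$ laws ($d\ge1$) have symmetric scores, with kurtosis
\[
 \frac95,\qquad\frac32,\qquad\frac{3(d+1)(d+2)(d+3)}{d(d+5)(d+7)}
\]
respectively, so they have $k=6$. The channel $P_s=\mathrm{Bernoulli}(p+s)$ is
regular with $F=1/(p(1-p))$, and it has $k=6$ when $p=1/2$.
\end{remark}

\begin{assumption}[Prior]\label{ass:prior}
The prior $\pi$ is a fixed sub-Gaussian law on $\R^r$ with mean zero and
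covariance $I_r$.
\end{assumption}

Let $X$ be the $N\times r$ matrix with rows $x_i$. We write $\PP_\pi$ for the law
of \eqref{eq:model} and $\QQ$ for the law with all $s_{ij}=0$. We write
$\overline\PP_\pi$ for the model with the normalized spike
$\overline X=\sqrt N X(X^{\mathsf T}X)^{-1/2}$ in place of $X$. On events of
vanishing probability where these objects are undefined, any convention may be used.

\subsection{The source problem}

Fix $\beta\in(1/2,1)$ and put $m=\lceil N^\beta\rceil$. Let $\Src_0$ be the law of
an $N\times m$ standard Gaussian matrix. Let $\Src_\pi$ be the law of
\[
 [X^\sharp,G_0]\,O,\qquad X^\sharp:=\sqrt{1-m^{-2}}\,X+m^{-1}\Xi .
\]
Here $\Xi$ and $G_0$ are standard Gaussian of sizes $N\times r$ and
$N\times(m-r)$, the matrix $O$ is Haar distributed on $O(m)$, and all are
independent. The rows are $N$ samples whose marginal on a hidden
$r$-dimensional subspace is a slightly smoothed copy of $\pi$. If $\pi$ has finite
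support, they are samples from a Gaussian mixture with unknown common covariance.

\begin{definition}[Hardness hypothesis]
We say that $\mathrm H(\pi,\beta)$ holds if every randomized polynomial-time test
$\cA$ satisfies $\Src_\pi(\cA=1)-\Src_0(\cA=1)\to0$.
\end{definition}

The standard prediction is that
\begin{equation}\label{eq:conj}
 \mathrm H(\pi,\beta)\text{ holds for }
 \begin{cases}
 \beta>2/3,&\text{for every }\pi,\\
 \beta>1/2,&\text{if the third moments of $\pi$ vanish.}
 \end{cases}
\end{equation}
The evidence consists of statistical query \cite{DKS,DKRS}, low-degree
\cite{MaoWein,DH} and sum-of-squares \cite{DKPP} lower bounds, each under its own
side conditions. The smoothing excludes the lattice algorithms \cite{ZSWB,DK},
which need an essentially noiseless discrete marginal.

As usual for such reductions, algorithms use real arithmetic. They may diagonalize
matrices, evaluate fixed functions of one variable, and sample from $P_0$ and from
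the uniform and normal laws.

\section{Main Results}\label{sec:results}

Throughout, Condition~\ref{cond:channel} and Assumption~\ref{ass:prior} hold, and
\begin{equation}\label{eq:range}
 0<\omega=\lambda F<1,\qquad \tfrac12<\beta<\beta_k .
\end{equation}

\subsection{The reduction and the threshold}

\begin{theorem}[Reduction up to the spectral threshold]\label{thm:reduction}
There is a randomized polynomial-time map $\mathcal R$, depending only on the
channel, $\lambda$ and $r$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The laws $\mathcal R(\Src_0)$ and $\QQ$ are mutually contiguous.
\item For every prior $\pi$ on $\R^r$, the laws $\mathcal R(\Src_\pi)$ and
$\PP_\pi$ are mutually contiguous.
\end{enumerate}
\end{theorem}

\begin{theorem}[Computational threshold]\label{thm:threshold}
Assume $\mathrm H(\pi,\beta)$.
\begin{enumerate}[label=(\roman*)]
\item Every polynomial-time test with $\QQ(\cA=1)\to0$ has $\PP_\pi(\cA=1)\to0$.
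\item Every polynomial-time estimator $\widehat M$, with values in the symmetric
matrices of Hilbert--Schmidt norm at most one, satisfies
$N^{-1}\Tr(\widehat MXX^{\mathsf T})\to0$ in probability.
\end{enumerate}
\end{theorem}

For $\omega>1$ both tasks are solved by the top eigenvalues and eigenvectors of
\eqref{eq:score-matrix} \cite{PWBM,KY}. So the constant $1$ cannot be increased.

\subsection{Block-model corollary}

Give $N$ vertices independent uniform labels in $\{1,\dots,q\}$. Join two vertices
with probability $p_{\rm in}$ if their labels agree and with probability
$p_{\rm out}$ otherwise. Suppose that the average density
$(p_{\rm in}+(q-1)p_{\rm out})/q$ equals $1/2$, and that $q\ge2$ and
$\sqrt N(p_{\rm in}-p_{\rm out})\ne0$ are fixed. Let $\pi_q$ be the uniform law on
the vertices of a centered regular simplex in $\R^{q-1}$ of radius $\sqrt{q-1}$.

\begin{corollary}[Kesten--Stigum threshold]\label{cor:sbm}
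Assume $\mathrm H(\pi_q,\beta)$ for some $\beta\in(1/2,5/7)$. If
\[
 4N(p_{\rm in}-p_{\rm out})^2<q^2,
\]
then no polynomial-time algorithm distinguishes the block model from $G(N,1/2)$
with vanishing error. Moreover, for each $\epsilon>0$, a polynomial-time algorithm
labels a fraction $1/q+\epsilon$ of the vertices correctly, up to a permutation of
the labels, only with probability $o(1)$.
\end{corollary}

\begin{proof}
Here $x_i\cdot x_j=q\mathbf 1_{\{\text{same label}\}}-1$. The graph is
\eqref{eq:model} with $P_s=\mathrm{Bernoulli}(1/2\pm s)$, $F=4$, $k=6$ and
$\lambda=N(p_{\rm in}-p_{\rm out})^2/q^2$. A labelling $\widehat X$ of the stated
accuracy has $\norm{\widehat X^{\mathsf T}X}_{\HS}\ge cN$. Apply
Theorem~\ref{thm:threshold}, with $\widehat M=\widehat X\widehat X^{\mathsf T}/(qN)$
in part (ii).
\end{proof}

Since $2/3<5/7$, the hypothesis follows from \eqref{eq:conj} with a polynomial margin.

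\subsection{Optimality of linear spectral statistics}

Let $r=1$. On a neighborhood of $[-2,2]$ put
\[
 \varphi_\omega(t):=-\tfrac12\log\bigl(1+\omega-\sqrt\omega\,t\bigr)-\tfrac14\omega t^2,
\]
and extend it to a smooth function with compact support. With $M$ as in
\eqref{eq:score-matrix}, define
\[
 \mathcal T_N:=\Tr\varphi_\omega(M)+\frac\lambda N\sum_{i<j}\ell_2(Y_{ij}),\qquad
 V:=\frac{\lambda^2}2\E_0\ell_2^2-\frac12\Bigl(\log(1-\omega)+\omega+\frac{\omega^2}2\Bigr).
\]

\begin{theorem}[Exact error of efficient tests]\label{thm:weak}
Let $r=1$, and let $\cA$ be any polynomial-time test.
\begin{enumerate}[label=(\roman*)]
\item If $\mathrm H(\pi,\beta)$ and $\mathrm H(\pi',\beta)$ hold, then
$\overline\PP_\pi(\cA=1)-\overline\PP_{\pi'}(\cA=1)\to0$.
\item If $\mathrm H(\cdot,\beta)$ holds for $\pi$ and for the Rademacher prior, then
\[
 \liminf_{N\to\infty}\bigl[\QQ(\cA=1)+\overline\PP_\pi(\cA=0)\bigr]
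 \ \ge\ \operatorname{erfc}\bigl(\sqrt{V/8}\bigr).
\]
A test that thresholds $\mathcal T_N$ attains this value in the limit.
\end{enumerate}
\end{theorem}

\section{Proof Architecture}\label{sec:arch}

\subsection{The reduction}

Let $\gamma$ be the standard normal density. Lemma~\ref{lem:completion} couples
$Y\sim P_0$ with a real variable $\zeta$, the \emph{completed score}. Its first
$k-1$ moments are those of $\gamma$, and $\E[\zeta\mid Y]=\alpha\ell(Y)/\sqrt F$
with $\alpha$ as close to one as we wish. Fix $\alpha,\theta\in(0,1)$ with
$\alpha\theta>\sqrt\omega$. Let $\nu$ be the density of $\zeta$, and put
$\nu_u=(1-u)\gamma+u\nu$ for $u\in[0,1]$.

On symmetric $N\times N$ matrices we use the inner product
$\langle B,B'\rangle=\frac12\Tr BB'$, with norm $|B|$. Let $\sQ_u$ be the law of a
symmetric matrix $J$ with independent entries, of density $\nu_u$ above the
diagonal and of law $N(0,2)$ on it. Thus $\sQ_0$ is the GOE. We always write
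\[
 S=J/\sqrt N,\qquad A=(1+\theta^2)I-\theta S .
\]
Since $\theta<1$, there is $\kappa>0$ with $1+\theta^2>\theta(2+\kappa)$. Fix
$g\in C_c^\infty(\R)$ that equals $\log(1+\theta^2-\theta t)$ near
$[-2-\kappa,2+\kappa]$, and put $a=e^g$. Then $a(S)=A$ on the set
\[
 \Omega:=\{\norm S_\op\le2+\kappa\}.
\]
For a symmetric matrix $h$, the \emph{tilted ensemble} is the probability measure
\begin{equation}\label{eq:tilt}
 \mu_{u,h}(\dd J):=e^{H(J)-\Lambda_u(h)}\sQ_u(\dd J),\qquad
 H(J):=\langle h,J\rangle+\frac{m-r}2\Tr g(S).
\end{equation}

On input $Z_0\in\R^{N\times m}$, the map $\mathcal R$ does the following.
\begin{enumerate}[label=(R\arabic*),leftmargin=3em]
\item Orthonormalize the columns: $U=Z_0(Z_0^{\mathsf T}Z_0)^{-1/2}$.
\item Draw $J'$ from the law proportional to $e^{-\frac r2\Tr g(S')}\sQ_0(\dd J')$,
and draw a standard Gaussian $N\times m$ matrix $G'$. Put
\[
 Z'=a(S')^{-1/2}G',\qquad\Gamma=Z'^{\mathsf T}Z',\qquad Z=U\Gamma^{1/2}.
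\]
\item Put $h=\theta ZZ^{\mathsf T}/\sqrt N$ and draw $J\sim\mu_{1,h}$.
\item Let $\tau^\circ$ be an independent copy of $\tau:=(N/m)\Tr\Gamma^{-1}$, and put
$\mathsf p=\min\{1,\tau^\circ\sqrt\omega/(\alpha\theta)\}$. Independently for
$i<j$, with probability $\mathsf p$ draw $Y_{ij}$ from the law of $Y$ given
$\zeta=J_{ij}$. Otherwise draw it from $P_0$.
\end{enumerate}
The law of $\Gamma$ is invariant under conjugation by $O(m)$. Hence the law of
$ZZ^{\mathsf T}$, and so that of the output, depends on $Z_0$ only through its
column span.

\subsection{Outline of the analysis}

In the planted case we can write
$ZZ^{\mathsf T}=\tX\tX^{\mathsf T}+GG^{\mathsf T}$, where $\tX$ spans the hidden
columns and $G$ has $m-r$ columns. The algorithm does not know this splitting, so
(R3) plants all $m$ directions. Suppose that, given $J$, the columns of $G$ were
independent $N(0,A^{-1})$ vectors. Integrating them out would give the factor
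$\det A^{-(m-r)/2}$, which the trace term in \eqref{eq:tilt} cancels. Only the tilt
by $\tX\tX^{\mathsf T}$ would remain, and that is a product measure. This argument
needs $A$ to be uniformly positive on the spectrum of a Wigner matrix, which is
where the threshold $\theta=1$ arises.

Step (R2) is chosen so that this picture is accurate for $u=0$. For $u=1$ the
normalization $\Lambda_1(h)$ is not rotation invariant, and the conditional law of
$G$ acquires an extra factor $e^{-D}$. Put
\[
 \eta:=\sqrt{m/N},
\]
the size of an off-diagonal entry of $h$. Moment matching and a cancellation of
Hermite polynomials bound $\nabla D$ by about $N\eta^k$ (Lemma~\ref{lem:defect}).
This bound diverges in the range of $m$ that we need. However, the law of $J$ feels
$D$ only through the conditional mean of $GG^{\mathsf T}$, and this gains one more
factor $\eta$ (Lemma~\ref{lem:contraction}). The resulting condition
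$N\eta^{k+1}\ll1$ is $\beta<\beta_k$.

Step (R4) converts completed scores to observations. It reproduces the channel to
first order in $s_{ij}$, which is enough for contiguity. For
Theorem~\ref{thm:weak} we remove the remaining discrepancies by deconvolution and
analytic continuation.

\section{Discussion and Further Directions}\label{sec:disc}

\paragraph*{Skewed priors with general channels.}
If the prior has a nonzero third moment and the channel violates
\eqref{eq:platy}, then \eqref{eq:conj} does not supply our hypothesis, because
$\beta_4<2/3$. This case includes the symmetric block model with $q\ge3$ at
densities other than $1/2$. We expect the same algorithm to work for larger
$\beta$, but have not proved it.

\paragraph*{Unbounded scores and sparse graphs.}
We use boundedness of $\ell$ to make $\nu$ a bounded perturbation of $\gamma$. In
sparse graphs the normalized score has diverging moments, and our estimates do not
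apply. The critical case $\omega=1$ is also not treated.

\paragraph*{Weak detection in higher rank.}
The reduction perturbs the signal strength by a random $r\times r$ matrix of size
$N^{-1/2}$. We can undo this perturbation only when it is a scalar. For this
reason Theorem~\ref{thm:weak} is stated for $r=1$.

\appendix

\section{Moment Completion and the Tilted Ensemble}\label{app:A}

Constants $c,C$ do not depend on $N$ or $u$, and $N$ is large. Since
$m\ge\sqrt N$, we have $\max\{m^{-1/2},N^{-1/4}\}\le\eta=o(1)$.

\subsection{The completed score}

\begin{lemma}[Moment completion]\label{lem:completion}
For every $\delta\in(0,1/2)$ there is a pair $(Y,\zeta)$ with $Y\sim P_0$ such that:
\begin{enumerate}[label=(\roman*)]
\item $\E[\zeta\mid Y]=\alpha\ell(Y)/\sqrt F$, where $\alpha=\alpha(\delta)\to1$ as
$\delta\to0$;
\item the moments of $\zeta$ of order less than $k$ are standard normal;
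\item the conditional density of $\zeta$ given $Y$, divided by $\gamma$, lies in
$[\delta,C]$ and has uniformly bounded first and second derivatives;
\item $\nu-\gamma=w^{(k)}$ for a function $w$ such that $w,\dots,w^{(k-1)}$ are
$O(\gamma)$, and $\psi_u:=w/\nu_u$ satisfies $|\psi_u|+|\psi_u'|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\bar\ell=\ell(Y)/\sqrt F$. Choose an independent, bounded, centered variable
$K$ of variance $\delta^2$ whose cumulants of orders $3,\dots,k-1$ are the negatives
of those of $\bar\ell$. For $k=4$ a two-point law does this, since its skewness is
arbitrary. For $k=6$ take a symmetric three-point law with fourth moment
$3\delta^4+3-\E\bar\ell^4$. It exists because this number is at least $\delta^4$ by
\eqref{eq:platy}. With an independent standard normal $\xi$, put
\[
 \zeta_0=\alpha_0(\bar\ell+K)+\delta\xi,\qquad
 \alpha_0=\sqrt{(1-\delta^2)/(1+\delta^2)}.
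\]
Let $\zeta=\zeta_0$ with probability $1-\delta$, and let $\zeta$ be an independent
standard normal otherwise. Then (i) holds with $\alpha=(1-\delta)\alpha_0$, and
(ii) holds. Given $Y$, the law of $\zeta_0$ is a mixture of normal laws with bounded
means and variance $\delta^2<1$. This gives (iii).

By (ii), for $j\le k$ the $j$-fold primitive of $\nu-\gamma$ taken from $-\infty$
equals the one taken from $+\infty$. It is therefore $O(\gamma(y)(1+|y|)^{-j})$.
Let $w$ be the $k$-fold primitive. Then (iv) follows from $\nu_u\ge\delta\gamma$
and $|\nu_u'/\nu_u|\le C(1+|y|)$.
\end{proof}

\subsection{Derivative bounds, spectral gap and sampling}

For an edge $e=(i,j)$ with $i<j$, let $\partial_e$ be the derivative in $J$ along
$V_e=E_{ij}+E_{ji}$. Put $t_{e,l}:=\partial_e^lH$.

\begin{lemma}[Trace derivatives]\label{lem:trace}
For all $J$ and $h$ we have $|\nabla H-h|\le Cm$ and
$\norm{\nabla^2H}_\op\le C\eta^2$. For $2\le l\le k$ and real numbers $b_e$,
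\[
 |t_{e,l}|\le CmN^{-l/2},\qquad
 \Bigl|\sum_eb_e\nabla t_{e,l}\Bigr|\le CmN^{-l/2}\Bigl(\sum_eb_e^2\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
The first bound follows from $\nabla H=h+(m-r)g'(S)/\sqrt N$. By Fourier inversion
and Duhamel's formula, the derivative of $\Tr g(S)$ with respect to $S$ along
$B_1,\dots,B_l$ is an integral of traces
$\Tr(U_1B_{\sigma(1)}\cdots U_lB_{\sigma(l)})$. Here $\sigma$ is a permutation, the
$U_i$ are unitaries that do not depend on the $B_i$, and the integrating measure has
total variation at most $C_l$. This gives the bounds on $\nabla^2H$ and $t_{e,l}$.

Now take $l$ copies of $V_e$ and one matrix $B$. Each trace is at most
$C\sum_{p,q\in\{i,j\}}|(U'BU'')_{pq}|$, with unitaries $U',U''$ independent of $e$.
The squares of these bounds sum over $e$ to at most $CN\norm B_\HS^2$. By
Minkowski's inequality,
\[
 \Bigl(\sum_e\langle\nabla t_{e,l},B\rangle^2\Bigr)^{1/2}
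 \le CmN^{-(l+1)/2}\sqrt N\,|B|.
\]
The last claim follows by duality.
\end{proof}

\begin{lemma}[Poincar\'e inequality and sampling]\label{lem:poincare}
Let $\mu=\mu_{u,h}$, where the coefficient $m-r$ in \eqref{eq:tilt} may be replaced
by any number in $[-m,m]$.
\begin{enumerate}[label=(\roman*)]
\item $\Var_\mu\Phi\le C\,\E_\mu|\nabla\Phi|^2$.
\item If $\Phi$ is $1$-Lipschitz, then $|\E_\mu\Phi-\E_{\sQ_u}\Phi|\le C(|h|+m)$.
\item If $|h|\le N^2$, then $\mu$ can be sampled in polynomial time with total
variation error at most $1/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use the argument of Helffer and Ledoux \cite{Ledoux}. Write
$\mu=e^{-\mathcal U}$ in the orthonormal coordinates $J_{ij}$ and $J_{ii}/\sqrt2$.
By Lemmas~\ref{lem:completion}(iii) and~\ref{lem:trace}, the conditional law of each
coordinate is a bounded perturbation of a uniformly log-concave law. So it has
spectral gap at least $c_0>0$. The off-diagonal part of $\nabla^2\mathcal U$ is that
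of $-\nabla^2H$, and has norm at most $C\eta^2$. Let $\mathcal L$ be the Langevin
generator of $\mu$. Bochner's identity and the one-dimensional gaps give
\begin{align*}
 \E_\mu(\mathcal L\Phi)^2
 &\ge\sum_p\E_\mu\bigl[(\partial_p^2\Phi)^2+\partial_p^2\mathcal U\,(\partial_p\Phi)^2\bigr]
 -C\eta^2\E_\mu|\nabla\Phi|^2\\
 &\ge(c_0-C\eta^2)\,\E_\mu|\nabla\Phi|^2,
\end{align*}
where $p$ runs over the coordinates. This is equivalent to (i).

(ii) The product measure $\sQ_u$ satisfies a logarithmic Sobolev inequality with a
uniform constant. Hence $\mathrm{KL}(\mu\,\|\,\sQ_u)\le C\E_\mu|\nabla H|^2\le
C(|h|+m)^2$, and $\Phi$ is sub-Gaussian under $\sQ_u$. The entropy inequality
bounds the difference of the means by $C\sqrt{\mathrm{KL}}$.

(iii) The $\chi^2$-divergence of $\sQ_0$ from $\mu$ is at most $\exp(N^C)$. By (i),
the Langevin diffusion started from $\sQ_0$ is within $1/(2N)$ of $\mu$ at time
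$N^{C+1}$. Its drift is $C$-Lipschitz and differs from $-J$ by at most $N^C$, so
its Euler scheme has polynomially bounded moments. By Girsanov's formula, as in
\cite{Dal}, an inverse polynomial step size adds an error of at most $1/(2N)$.
\end{proof}

Thus (R2) and (R3) run in polynomial time with error $o(1)$. So does (R4), by
rejection sampling from $P_0$ and Lemma~\ref{lem:completion}(iii). From now on we
treat all samplers as exact.

\section{Total Variation Analysis of the Planted Subspace}\label{app:B}

Let $r'\in\{0,r\}$ and $n=m-r'$. The case $r'=0$ is the null case. In this appendix
$X$ is a deterministic $N\times r'$ matrix that is \emph{regular}, meaning that
\[
 X^{\mathsf T}X=NI_{r'},\qquad\max_i|x_i|\le\log N .
\]
The input is $Z_0=[X,G_0]$, with $G_0$ standard Gaussian of size $N\times n$. Let
$\bP_u$ be the joint law of the variables in (R1)--(R3) when $J$ is drawn from
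$\mu_{u,h}$. The law of $Z$ does not depend on $u$. We abbreviate
$\E_{\mu_{u,h}}$ to $\langle\cdot\rangle_u$. All estimates are uniform in $u$ and
in regular $X$.

Given $Z$, choose $O\in O(m)$ uniformly among the matrices for which the first $r'$
columns of $ZO$ span the column space of $X$. Write
\[
 ZO=[\tX,G],\qquad \tih=\theta\tX\tX^{\mathsf T}/\sqrt N,
\]
and define the probability measure
\[
 \sT_{u,\tX}(\dd J)\propto
 \exp\Bigl(\langle\tih,J\rangle+\frac{r'-r}2\Tr g(S)\Bigr)\sQ_u(\dd J).
\]
For $r'=r$ it has independent entries. The goal of this appendix is the following.

\begin{proposition}[Only the hidden columns remain]\label{prop:main}
Under \eqref{eq:range},
\[
 \bE_1\,\TV\bigl(\mathrm{Law}(J\mid\tX),\,\sT_{1,\tX}\bigr)\longrightarrow0 .
\]
\end{proposition}

We write $\xi\prec b$, or $\xi=O_\prec(b)$, if
$\norm\xi_{L^p}\le C_{p,\epsilon}N^\epsilon b$ for all $p<\infty$ and $\epsilon>0$,
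for large $N$. This relation is preserved by products, conditional expectations and
maxima over polynomially many indices. An event is \emph{negligible} if its
probability is $O(N^{-K})$ for every $K$. The quantities to which we apply this
notation are bounded by polynomials in $N$, the Gaussian inputs, $|J|$,
$\norm{\Gamma^{-1}}_\op$ and $\norm{(Z_0^{\mathsf T}Z_0)^{-1}}_\op$. Their $L^p$
norms are polynomial in $N$, so negligible events may be discarded.

\subsection{A priori estimates}

Let $z_i$ be the rows of $Z$, and let $\rho_{\rm sc}$ be the semicircle law. The
formula for its Stieltjes transform at $\theta+1/\theta$ gives
\begin{equation}\label{eq:one}
 \int a^{-1}\,\dd\rho_{\rm sc}=1 .
\end{equation}

\begin{lemma}[Size and concentration]\label{lem:apriori}
Under $\bP_u$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item Outside a negligible event,
$\norm{\Gamma-NI}_\op+\norm{Z_0^{\mathsf T}Z_0-NI}_\op\le CN\eta$.
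\item For $i\ne j$ we have $z_i\cdot z_j\prec\sqrt m$, that is, $h_{ij}\prec\eta$.
\item If $\Phi$ is $1$-Lipschitz, then $\Phi(J)-\bE_u\Phi(J)\prec1$.
\item For $\phi\in\{g',1/a\}$ and $i\ne j$,
\[
 \phi(S)_{ij}\prec N^{-1/2},\qquad
 \phi(S)_{ii}=\int\phi\,\dd\rho_{\rm sc}+O_\prec(\eta).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use repeatedly that a Lipschitz function on $\R$ acts on symmetric matrices as a
Lipschitz map for the Hilbert--Schmidt norm. In particular $\phi(S)_{ij}$ is
$CN^{-1/2}$-Lipschitz in $J$, and $N^{-1}\Tr\phi(S)$ is $CN^{-1}$-Lipschitz. The
mean of the latter under $\sQ_u$ is $\int\phi\,\dd\rho_{\rm sc}+O(N^{-1/4})$
\cite{Bai}. Also, the law of $(G_0,G',J')$ is uniformly log-concave, so Lipschitz
functions of these variables have Gaussian concentration.

(i) These facts, Lemma~\ref{lem:poincare}(ii) and \eqref{eq:one} give
$\Tr a(S')^{-1}=N+O(N\eta)$ outside a negligible event. Given $S'$, the
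Hanson--Wright inequality and a net argument \cite{Ver} show that
$\Gamma=G'^{\mathsf T}a(S')^{-1}G'$ is within $C\sqrt{Nm}$ of $(\Tr a(S')^{-1})I$
with probability at least $1-e^{-m}$. The bound for $Z_0$ is the usual one for
Gaussian matrices.

(ii) Let $B$ be a random symmetric operator on a space of dimension $d\ge m$, with
law invariant under conjugation. For fixed vectors $v,v'$, the Hanson--Wright
inequality and polarization give
\[
 v^{\mathsf T}Bv'=d^{-1}(\Tr B)\,v\cdot v'+d^{-1}|v||v'|\norm B_\HS\,O_\prec(1).
\]
The matrix $UU^{\mathsf T}-XX^{\mathsf T}/N$ is a uniformly random projection of
rank $n$ in the orthogonal complement of $X$. So the rows of $U$ satisfy
$|U_i|^2\prec m/N$ and $U_i\cdot U_j\prec\sqrt m/N$. Now apply the same fact to
$z_i\cdot z_j=U_i^{\mathsf T}\Gamma U_j$, conditionally on $U$.

(iii) By Lemma~\ref{lem:poincare}(i), $\Phi-\langle\Phi\rangle_u\prec1$. The gradient
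of $\langle\Phi\rangle_u$ in $h$ is $\Cov_{\mu_{u,h}}(\Phi,J)$, whose norm is at most
$C$ by the same inequality. Let $\mathcal G$ be the set on which all singular values
of $Z_0/\sqrt N$ and $G'/\sqrt N$ lie in $[1/2,2]$. Its complement is negligible. On
$\mathcal G$, the matrices $\sqrt NU$ and $\Gamma/\sqrt N$ are $C$-Lipschitz
functions of $(Z_0,G',J')$, and hence so is $h=\theta U\Gamma U^{\mathsf T}/\sqrt N$.
Extend $\langle\Phi\rangle_u$ from $\mathcal G$ to a globally $C$-Lipschitz function
of $(Z_0,G',J')$ and apply Gaussian concentration.

(iv) The extension just used is also Lipschitz in $X$. So exchanging two rows of $X$
changes $\bE_u\phi(S)_{ij}$ by at most $CN^{-1/2}\log N$, for any $i,j$. The
construction is equivariant under permutations of the rows. It follows that, for
fixed $i$, the numbers $\bE_u\phi(S)_{ij}$ with $j\ne i$ differ by at most
$CN^{-1/2}\log N$. Their squares sum to at most $C$, so each is $O(N^{-1/2}\log N)$.
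In the same way the numbers $\bE_u\phi(S)_{ii}$ differ by at most $CN^{-1/2}\log N$.
Their average is $\int\phi\,\dd\rho_{\rm sc}+O(\eta)$ by
Lemma~\ref{lem:poincare}(ii), since $|h|\le CN\eta$ by (i). Now apply (iii).
\end{proof}

\subsection{The hidden frame}

The matrix $Z'$ in (R2) has density
\begin{equation}\label{eq:f}
 f(Z)=c_N\int\exp\Bigl(\frac{m-r}2\Tr g(S)-\frac12\Tr Z^{\mathsf T}a(S)Z\Bigr)\sQ_0(\dd J).
\end{equation}
It is invariant under orthogonal transformations on both sides.

\begin{lemma}[Conditional law and scale]\label{lem:frame}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Given $\tX$, the density of $G$ is proportional to
$f(Z)\det(Z^{\mathsf T}Z)^{r'/2}$, evaluated at $Z=[\tX,G]$.
\item Let $r'=r$. Then $\tau^\circ\to1$ in probability, and
\[
 \tau^\circ\tX\tX^{\mathsf T}=X\bigl(I_r+N^{-1/2}\xi_N\bigr)X^{\mathsf T},
\]
where $\xi_N$ is a tight sequence of matrices whose law does not depend on $X$.
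For $r=1$, every limit law of $\xi_N$ is a scale mixture of centered normal laws.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The construction is equivariant under $O(N)$. We may therefore multiply $Z_0$
and $X$ on the left by an independent Haar matrix. We may also multiply $Z_0$ on the
right by one. Then $U$ is a Haar frame, and $\spn X=U\mathcal P$ for a uniform
$r'$-plane $\mathcal P\subset\R^m$, with $U,\mathcal P,\Gamma$ independent. By polar
decomposition $Z=U\Gamma^{1/2}$ has density $f$. This settles the case $r'=0$.

In general $\spn X=Z\Gamma^{-1/2}\mathcal P$. The plane $\Gamma^{-1/2}\mathcal P$ has
the matrix angular Gaussian law \cite{Chikuse}. Its density with respect to the
uniform law, at the plane with orthonormal basis $o$, is
$\det(\Gamma)^{r'/2}\det(o^{\mathsf T}\Gamma o)^{-m/2}$. So the pair $(Z,O)$ has
density
\[
 f(Z)\det(Z^{\mathsf T}Z)^{r'/2}\det(\tX^{\mathsf T}\tX)^{-m/2}
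\]
with respect to Lebesgue measure times Haar measure. Changing variables from $Z$ to
$ZO=[\tX,G]$ shows that $[\tX,G]$ has the same density. The last factor depends only
on $\tX$.

(ii) Let $W=U\Gamma^{-1}U^{\mathsf T}$, the pseudoinverse of $ZZ^{\mathsf T}$. From
$Z^{\mathsf T}WZ=I$ we get $\tX^{\mathsf T}W\tX=I$. Since $\tX$ and $X$ have the same
span,
\[
 \tX\tX^{\mathsf T}=X(X^{\mathsf T}WX)^{-1}X^{\mathsf T},\qquad
 X^{\mathsf T}WX=\tau I_r+o^{\mathsf T}Bo .
\]
Here $o=U^{\mathsf T}X/\sqrt N$ has orthonormal columns and
$B=N\Gamma^{-1}-\tau I$. The matrix $B$ is traceless, invariant in law under
conjugation, and independent of $o$. So we may take $o$ to be a Haar frame, and the
law of $\xi_N$ does not depend on $X$.

By Lemma~\ref{lem:apriori}(i), $|\tau-1|+\norm B_\op\le C\eta$ with probability
$1-o(1)$. Given such a $\Gamma$,
\[
 \E\norm{o^{\mathsf T}Bo}_\HS^2\le C\norm B_\HS^2/m^2\le C/N .
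\]
On $\mathcal G$, the variable $\tau$ is a $C(Nm)^{-1/2}$-Lipschitz function of
$(G',J')$. Hence $\sqrt N(\tau-\tau^\circ)\to0$ in probability. It follows that
$\xi_N=-\sqrt N\,o^{\mathsf T}Bo+o_{\PP}(1)$, which is tight.

For $r=1$, write $o$ as a normalized Gaussian vector $(\chi_p)_{p\le m}$ in an
eigenbasis of $B$. Then $\xi_N=\sum_pc_p(\chi_p^2-1)+o_{\PP}(1)$, where the $c_p$ are
functions of $B$ with $|c_p|\le Cm^{-1/2}$. Conditionally on $B$, the characteristic
function of the sum is $\exp(-t^2\sum_pc_p^2)+o(1)$, and $\sum_pc_p^2\le C$. This
proves the last claim.
\end{proof}

\subsection{The defect of rotational invariance}

With $h=\theta ZZ^{\mathsf T}/\sqrt N$, define
\[
 D_u(Z):=\Lambda_u(h)-\frac{1+\theta^2}2\norm Z_\HS^2-\log f(Z)
 -\frac{r'}2\log\det(Z^{\mathsf T}Z).
\]
This function is invariant under $Z\mapsto ZO$. By Lemma~\ref{lem:frame}(i), the law
of $(G,J)$ given $\tX$ is proportional to
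\begin{equation}\label{eq:joint}
 \exp\Bigl(\frac n2\Tr g(S)-\frac12\Tr G^{\mathsf T}AG-D_u([\tX,G])\Bigr)
 \,\dd G\;\sT_{u,\tX}(\dd J).
\end{equation}
Call $u$ \emph{confined} if $\bE_v\norm S_\op\le2+\kappa/2$ for all $v\le u$. In that
case $\Omega^c$ is negligible under each of these $\bP_v$, by
Lemma~\ref{lem:apriori}(iii). We show at the end of the appendix that $u=1$ is
confined.

\begin{lemma}[Gradient of the defect]\label{lem:defect}
If $u$ is confined, then $\norm{\nabla D_u(Z)}_\HS\prec1+N\eta^k$.
\end{lemma}

\begin{proof}
Let $\mu'_Z$ be the law of $J'$ given $Z'=Z$, which is proportional to the integrand
in \eqref{eq:f}. Differentiation gives
\begin{equation}\label{eq:gradD}
 \nabla D_u=\frac\theta{\sqrt N}\bigl(\langle J\rangle_u-\langle J\rangle_0\bigr)Z
 +\bigl(\E_{\mu'_Z}a(S)-\langle A\rangle_0\bigr)Z-r'Z\Gamma^{-1}.
\end{equation}
The last term has norm $O_\prec(\eta)$. The measures $\mu'_Z$ and $\mu_{0,h}$ agree
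when conditioned on $\Omega$. The number $\mu'_Z(\Omega^c)$ depends only on $\Gamma$,
so its mean is $\PP(\norm{S'}_\op>2+\kappa)$. This probability and
$\bP_0(\Omega^c)$ are negligible. Hence the middle term has norm $O_\prec(1)$. It
remains to bound the first term.

\paragraph{Step 1: interpolation.}
Fix $v\le u$. Put $B_{e,l}=e^{-H}\partial_e^le^H$. This is the complete Bell
polynomial in $t_{e,1},\dots,t_{e,l}$, and it satisfies
$\partial B_{e,l}/\partial t_{e,j}=\binom ljB_{e,l-j}$. By
Lemma~\ref{lem:completion}(iv) and $k$ integrations by parts in each entry,
\[
 \partial_v\Lambda_v(h)=\langle\Psi\rangle_v,\qquad
 \Psi:=\sum_e\psi_v(J_e)B_{e,k}.
\]
Among the $t_{e,l}$, only $t_{e,1}=h_e+(m-r)g'(S)_e/\sqrt N$ depends on $h$. Since
$\nabla\Lambda_v=\langle J\rangle_v$, we obtain
\begin{equation}\label{eq:dJ}
 \partial_v\langle J\rangle_v=\mathcal K+\Cov_{\mu_{v,h}}(\Psi,J),\qquad
 \mathcal K_e:=k\langle\psi_v(J_e)B_{e,k-1}\rangle_v,\quad \mathcal K_{ii}:=0.
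\end{equation}
On $\Omega$, for $e=(i,j)$,
\[
 t_{e,2}=-\frac{(m-r)\theta^2}N\bigl((A^{-1})_{ii}(A^{-1})_{jj}+(A^{-1})_{ij}^2\bigr).
\]
Lemmas~\ref{lem:trace} and~\ref{lem:apriori}, with \eqref{eq:one} and
$m\ge\sqrt N$, therefore give, under $\bP_v$,
\begin{equation}\label{eq:t}
 t_{e,1}=h_e+O_\prec(\eta^2),\qquad
 t_{e,2}=-\theta^2\eta^2+O_\prec(\eta^3),\qquad
 t_{e,l}=O(\eta^{l+1})\quad(l\ge3).
\end{equation}
In particular $B_{e,l}\prec\eta^l$.

\paragraph{Step 2: the covariance term.}
We have
\[
 \nabla\Psi=\sum_e\psi_v'(J_e)B_{e,k}V_e
 +\sum_{l=1}^k\binom kl\sum_e\psi_v(J_e)B_{e,k-l}\nabla t_{e,l}.
\]
The first sum has norm $O_\prec(N\eta^k)$. By Lemma~\ref{lem:trace}, the term $l=1$
has norm $O_\prec(\eta^2\cdot N\eta^{k-1})$, and each term with $l\ge2$ has norm
$O_\prec(\eta^l\cdot N\eta^{k-l})$. The Poincar\'e inequality, applied to $\Psi$ and
to linear functions of $J$, gives $|\Cov_{\mu_{v,h}}(\Psi,J)|\prec N\eta^k$.

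\paragraph{Step 3: the main term.}
Let $\He_l$ be the monic Hermite polynomials orthogonal for $\gamma$. The Bell
polynomial of order $l$ at $(x,-\sigma^2,0,\dots,0)$ equals
$\sigma^l\He_l(x/\sigma)$. So \eqref{eq:t} gives
\[
 B_{e,k-1}=(\theta\eta)^{k-1}\mathcal H_e+O_\prec(\eta^k),\qquad
 \mathcal H_{ij}:=\He_{k-1}\bigl(z_i\cdot z_j/\sqrt m\bigr),\quad\mathcal H_{ii}:=0.
\]
Let $\bar w=\int w$. The function
$\chi(y)=\nu_v(y)^{-1}\int_{-\infty}^y(\psi_v-\bar w)\nu_v$ is bounded. Integration by
parts gives
$\langle\psi_v(J_e)\rangle_v-\bar w=-\langle\chi(J_e)t_{e,1}\rangle_v\prec\eta$. Hence
$\mathcal K_e=k\bar w(\theta\eta)^{k-1}\mathcal H_e+O_\prec(\eta^k)$. Integrating
\eqref{eq:dJ} over $v\in[0,u]$ yields
\begin{equation}\label{eq:meanJ}
 \bigl\|\langle J\rangle_u-\langle J\rangle_0
 -uk\bar w(\theta\eta)^{k-1}\mathcal H\bigr\|_\HS\prec N\eta^k .
\end{equation}

\paragraph{Step 4: Hermite cancellation.}
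Since $\norm Z_\op\prec\sqrt N$, the lemma follows from \eqref{eq:gradD} and
\eqref{eq:meanJ} once we show that
\begin{equation}\label{eq:cancel}
 \norm{\mathcal HZ}_\HS\prec N\sqrt m .
\end{equation}
We have $Z=Z_0(Z_0^{\mathsf T}Z_0)^{-1/2}\Gamma^{1/2}$, so by
Lemma~\ref{lem:apriori}(i) we may replace the factor $Z$ by $Z_0$. Let $y_i$ be the
rows of $G_0$. Put $\mathcal H'_{ij}=\He_{k-1}(y_i\cdot y_j/|y_i|)$ for $i\ne j$, and
$\mathcal H'_{ii}=0$. Then
\begin{gather*}
 m^{-1/2}\norm{ZZ^{\mathsf T}-Z_0Z_0^{\mathsf T}}_\HS
 \le\norm{\Gamma-Z_0^{\mathsf T}Z_0}_\op\prec N\eta,\\
 m^{-1/2}(Z_0Z_0^{\mathsf T})_{ij}-y_i\cdot y_j/|y_i|\prec m^{-1/2}\le\eta
 \qquad(i\ne j).
\end{gather*}
All arguments of $\He_{k-1}$ are $O_\prec(1)$. Hence
$\norm{\mathcal H-\mathcal H'}_\HS\prec N\eta$, and this difference contributes
$O_\prec(N\sqrt m)$ to \eqref{eq:cancel}.

Finally, fix a row $i$ and a column $p$, and condition on $y_i$. The terms
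$\mathcal H'_{ij}(Z_0)_{jp}$, $j\ne i$, are independent and $O_\prec(1)$. They are
centered, because $(Z_0)_{jp}$ is an affine function of $y_j$ and $k-1\ge2$. So each
of the $Nm$ entries of $\mathcal H'Z_0$ is $O_\prec(\sqrt N)$. This proves
\eqref{eq:cancel}.
\end{proof}

\subsection{Contraction and confinement}

\begin{lemma}[Contraction of Fisher information]\label{lem:contraction}
If $u$ is confined, then
\[
 \bE_u\,\TV\bigl(\mathrm{Law}(J\mid\tX),\sT_{u,\tX}\bigr)^2
 \le\frac CN\,\bE_u\bigl[m\norm{\nabla D_u}_\HS^2+\norm{\nabla D_u}_\HS^4\bigr]+\frac1N .
\]
Under \eqref{eq:range} the right side tends to zero.
\end{lemma}

\begin{proof}
Let $L(J)$ be the density of $\mathrm{Law}(J\mid\tX)$ with respect to $\sT_{u,\tX}$.
The Hellinger bound on total variation and Lemma~\ref{lem:poincare}(i) give
\begin{equation}\label{eq:hell}
 \TV^2\le1-\Bigl(\int\sqrt L\,\dd\sT_{u,\tX}\Bigr)^2=\Var_{\sT_{u,\tX}}\sqrt L
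 \le C\,\bE_u\bigl[|\nabla\log L|^2\bigm|\tX\bigr].
\end{equation}
Write $\E_*$ for the expectation over $G$ given $(\tX,J)$. By \eqref{eq:joint},
\[
 \nabla\log L=N^{-1/2}\bigl(\theta\,\E_*GG^{\mathsf T}+n\,g'(S)\bigr).
\]
The event $\Omega^c$ is negligible. On $\Omega$ we have $g'(S)=-\theta A^{-1}$, so
\[
 \nabla\log L=\theta N^{-1/2}B,\qquad B:=\E_*GG^{\mathsf T}-nA^{-1}.
\]
The conditional density of $G$ is proportional to
$f(Z)\det(Z^{\mathsf T}Z)^{r'/2}e^{\langle h,J\rangle-\Lambda_u(h)}$. It is locally
Lipschitz. It has Gaussian decay, because $f$ does and
$\Lambda_u(h)\ge|h|^2/2-CN^2$. Integration by parts therefore gives
$\E_*[(AG+\nabla_GD_u)G^{\mathsf T}]=nI$, that is,
\[
 B=-A^{-1}\E_*\bigl[(\nabla_GD_u)G^{\mathsf T}\bigr].
\]
Put $\mathcal I=\E_*\norm{\nabla D_u}_\HS^2$. Since $\norm{A^{-1}}_\op\le C$ on
$\Omega$, the Cauchy--Schwarz inequality gives
\begin{align*}
 \norm B_\HS^2&=-\E_*\Tr\bigl[(BG)^{\mathsf T}A^{-1}\nabla_GD_u\bigr]
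 \le C\sqrt{\mathcal I}\,\bigl(\Tr B^2(nA^{-1}+B)\bigr)^{1/2}\\
 &\le C\sqrt{\mathcal I}\,\norm B_\HS\bigl(m+\norm B_\HS\bigr)^{1/2}.
\end{align*}
Hence $\norm B_\HS^2\le C(m\mathcal I+\mathcal I^2)$. Together with \eqref{eq:hell}
and Jensen's inequality, this proves the bound.

By Lemma~\ref{lem:defect}, for any $\epsilon>0$ the bound is at most
\[
 C_\epsilon N^\epsilon\bigl(\eta^2+N^2\eta^{2k+2}+N^3\eta^{4k}\bigr).
\]
Since $\beta<\beta_k$, we have $\eta^{k+1}\le N^{-1-c}$. So the second term in the
bracket is at most $N^{-2c}$, and the third is at most
$N^{3-4k/(k+1)}\le N^{-1/5}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemma~\ref{lem:contraction} it suffices to show that $u=1$ is confined. We claim
that
\begin{equation}\label{eq:boot}
 \bP_u\bigl(\norm S_\op\le2+\kappa/4\bigr)=1-o(1)
\end{equation}
for $u=0$, and uniformly over confined $u$. By Lemma~\ref{lem:apriori}(iii),
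\eqref{eq:boot} implies $\bE_u\norm S_\op\le2+\kappa/3$. The function
$u\mapsto\bE_u\norm S_\op$ is continuous, so there can then be no first $u$ at which
it reaches $2+\kappa/2$. It remains to prove the claim.

Let $u=0$. The measure $\mu_{0,h}$ is log-concave by Lemma~\ref{lem:trace}. By
Pr\'ekopa's theorem, $\vartheta(t)=\log\mu_{0,h}(\norm S_\op\le t)$ is concave. The
event $\norm{S'}_\op>2+\kappa/4$ is negligible, so with probability $1-o(1)$ we have
$\mu'_Z(\norm S_\op>2+\kappa/4)\le N^{-2}$. Since $\mu'_Z$ and $\mu_{0,h}$ agree
conditionally on $\Omega$, this gives
$\vartheta(2+\kappa)-\vartheta(2+\kappa/4)\le2N^{-2}$. By concavity,
$\vartheta(N)-\vartheta(2+\kappa/4)\le C/N$. Also $\vartheta(N)=o(1)$, because
Lemma~\ref{lem:poincare}(ii) gives $\langle\norm S_\op\rangle_0\le C\sqrt m$ with
probability $1-o(1)$. This proves \eqref{eq:boot} for $u=0$.

Let $u$ be confined. By Lemma~\ref{lem:contraction} we may draw $J$ from
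$\sT_{u,\tX}$. If $r'=0$, this is $\sQ_u$ tilted by the exponential of a
$C$-Lipschitz function. It is therefore contiguous to $\sQ_u$, under which
$\norm S_\op\to2$.

If $r'=r$, the entries are independent and uniformly sub-Gaussian, with means
$\tih_{ij}+O(\tih_{ij}^2)$ and variances $1+\delta_{ij}+O(|\tih_{ij}|)$. By
Lemma~\ref{lem:frame}(ii), with probability $1-o(1)$ we have
$\max|\tih_{ij}|\le CN^{-1/2}\log^2N$ and $\norm{\tih}_\op/\sqrt N=\theta+o(1)$.
Standardizing the entries shows that $S$ is within $o_\PP(1)$ in operator norm of a
Wigner matrix plus $\tih/\sqrt N$. For Wigner matrices with uniformly subexponential
entries, a deterministic deformation of bounded rank and norm at most $1-c$ leaves
the operator norm at $2+o_\PP(1)$ \cite[Theorem~2.7]{KY}. This proves
\eqref{eq:boot}.
\end{proof}

\section{Completion of the Proofs}\label{app:C}

\subsection{Contiguity, detection and recovery}

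\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
(i) Apply Proposition~\ref{prop:main} with $r'=0$. The law of $J$ is within $o(1)$ of
$\sQ_1$ tilted by $e^{-\frac r2\Tr g(S)}$. The exponent is $C$-Lipschitz in $J$, hence
sub-Gaussian under $\sQ_1$. So the normalized tilt and its reciprocal have bounded
moments, and the two laws are mutually contiguous. Step (R4) maps $\sQ_1$ exactly to
$\QQ$.

(ii) The normalization $\overline{X^\sharp}$ has the same span as $X^\sharp$, and it
is regular with probability $1-o(1)$. Apply Proposition~\ref{prop:main} to it. Up to
an error $o(1)$, the $J_{ij}$ are independent given $(X,\Xi,\tX,\tau^\circ)$, with
densities proportional to $e^{\tih_{ij}y}\nu(y)$. By
Lemma~\ref{lem:completion}(i),(iii), the output $Y_{ij}$ then has $P_0$-density
\begin{equation}\label{eq:out}
 1+\mathsf p\Bigl(\frac{\alpha\tih_{ij}}{\sqrt F}\,\ell+\tih_{ij}^2\,\ell_3\Bigr)
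 +O(|\tih_{ij}|^3),\qquad
 \ell_3(y):=\tfrac12\bigl(\E[\zeta^2\mid Y=y]-1\bigr),
\end{equation}
where $\ell_3$ is bounded. We have
$X^{\sharp\mathsf T}X^\sharp/N=I+O_\PP(N^{-1/2})$. By Lemma~\ref{lem:frame}(ii) and
the choice of $\mathsf p$, the coefficient of $\ell$ is therefore
\[
 \sqrt{\lambda/N}\;x_i^{\sharp\mathsf T}\bigl(I+O_\PP(N^{-1/2})\bigr)x_j^\sharp,
\]
with the same matrix for all $i,j$.

Put $d_i=1+|x_i|^2+|\Xi_i|^2$, where $\Xi_i$ is the $i$th row of $\Xi$. Since
$1/m\le N^{-1/2}$, the density \eqref{eq:out} differs from that of $P_{s_{ij}}$ by at
most $O_\PP(1)\,d_id_j/N$, uniformly in $i,j$. The squares of these bounds have a sum
that is $O_\PP(1)$. With probability $1-o(1)$ all the densities lie in $[1/2,2]$. So
the two conditional product laws have $\chi^2$-divergences $O_\PP(1)$ in both
directions. This implies mutual contiguity of the mixtures.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
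(i) Suppose that $\QQ(\cA=1)\to0$. By Theorem~\ref{thm:reduction}(i), the
polynomial-time test $\cA\circ\mathcal R$ outputs $1$ with vanishing probability under
$\Src_0$. By $\mathrm H(\pi,\beta)$ the same holds under $\Src_\pi$.
Theorem~\ref{thm:reduction}(ii) gives $\PP_\pi(\cA=1)\to0$.

(ii) We use a standard hold-out argument; compare \cite{Li}. Choose $\epsilon>0$ with
$(1+\epsilon^2)\omega<1$, and consider the channel $P_s\otimes P_{\epsilon s}$ with
output $(Y,Y')$. It is regular, with score $\ell(Y)+\epsilon\ell(Y')$ and Fisher
information $(1+\epsilon^2)F$. Cumulants add, so it satisfies \eqref{eq:platy}
whenever $(P_s)$ does. Thus (i) applies to it. Let
\[
 T=\sum_{i<j}\widehat M_{ij}(Y)\,\ell(Y'_{ij}).
\]
Under the null, $\E T^2\le F$. By (i), $|T|\le N^{1/4}$ with probability $1-o(1)$ under
the planted law as well. Under that law, conditioning on $(X,Y)$ gives
\[
 T=\tfrac12\epsilon F\sqrt{\lambda/N}\,\Tr(\widehat MXX^{\mathsf T})+O_\PP(1).
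\]
The claim follows.
\end{proof}

\subsection{Independence of the prior}

\begin{proof}[Proof of Theorem~\ref{thm:weak}(i)]
Put $\mathsf p_\infty=\sqrt\omega/(\alpha\theta)<1$ and
$\ell_*=\mathsf p_\infty\theta^2\ell_3/\lambda$. Let $\bar x$ be the normalized spike,
and put $s_{ij}=\sqrt{\lambda/N}\,\bar x_i\bar x_j$. For $\sigma,b\in\mathbb C$ define
the complex measure
\[
 \mathsf L^{\sigma,b}_{\bar x}:=\bigotimes_{i<j}
 \Bigl[1+\Bigl(1+\frac\sigma{\sqrt N}\Bigr)s_{ij}\ell
 +s_{ij}^2\bigl(\ell_*+b(\ell_2-\ell_*)\bigr)\Bigr]P_0 .
\]
Let $\mathcal E$ be the event that $\max|\bar x_i|\le\log N$ and
$\sum\bar x_i^4\le C_0N$. For large $C_0$ it has probability $1-o(1)$ under both
priors. Put
\[
 \Delta_N(\sigma,b):=(\E_\pi-\E_{\pi'})\Bigl[\mathbf 1_{\mathcal E}
 \int\PP(\cA(Y)=1)\,\mathsf L^{\sigma,b}_{\bar x}(\dd Y)\Bigr].
\]
On $\mathcal E$ we have $\sum s_{ij}^6\to0$, so $\mathsf L^{0,1}_{\bar x}$ is within
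$o(1)$ of the true conditional law of $Y$. We must therefore show that
$\Delta_N(0,1)\to0$.

Each factor of $\mathsf L^{\sigma,b}_{\bar x}$ has total mass one. Hence, on
$\mathcal E$,
\[
 \int\Bigl|\frac{\dd\mathsf L^{\sigma,b}_{\bar x}}{\dd\mathsf L^{0,0}_{\bar x}}\Bigr|^2
 \dd\mathsf L^{0,0}_{\bar x}
 \le\prod_{i<j}\Bigl(1+C\frac{|\sigma|^2s_{ij}^2}N+C|b|^2s_{ij}^4\Bigr)
 \le e^{C(|\sigma|^2+|b|^2)} .
\]
So the polynomials $\Delta_N$ are locally uniformly bounded. By Montel's theorem,
every subsequence has a further subsequence along which $\Delta_N$ converges locally
uniformly to an entire function $\Delta$. We may also assume that $\xi_N$ from
Lemma~\ref{lem:frame} converges in law to some $\xi$. For fixed real parameters the
measures are eventually probability measures, so $|\Delta|\le1$ on $\R^2$.

We now realize some real parameter values by a reduction. Choose a bounded function
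$\chi$ with
\[
 \E\chi(\zeta)=\E[\zeta\chi(\zeta)]=0,\qquad
 \E[\zeta^2\chi(\zeta)]=\frac{2\lambda}{\theta^2(1-\mathsf p_\infty)} .
\]
Fix $\sigma\in\R$ and a small $b\in\R$, and modify (R4) in two ways. Replace
$\mathsf p$ by $\mathsf p(1+\sigma/\sqrt N)$. Replace each draw from $P_0$ by a draw
from the probability measure $[1+b\chi(J_{ij})(\ell_2-\ell_*)]P_0$.

Repeat the computation of \eqref{eq:out}, using Lemma~\ref{lem:frame}(ii). Since
$\beta>1/2$, the smoothing of the spike changes each $s_{ij}$ by $O(N^{-1-c})$ with
probability $1-o(1)$. We find that the density of $Y_{ij}$ differs from the
corresponding factor of $\mathsf L^{\sigma+\xi_N,b}_{\bar x}$ by at most
$o_\PP(1)(s_{ij}^2+N^{-1})$, uniformly in $i,j$. The squares of these bounds sum to
$o_\PP(1)$. So the output law is within $o(1)$ of the mixture of the measures
$\mathsf L^{\sigma+\xi_N,b}_{\bar x}$, where $\xi_N$ is independent of $\bar x$.

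By the two hypotheses, no polynomial-time test separates $\Src_\pi$ from
$\Src_{\pi'}$. Apply this to the modified reduction followed by $\cA$. Since $\xi_N$
is tight, we obtain
\[
 \E\,\Delta(\sigma+\xi,b)=0\qquad\text{for all $\sigma\in\R$ and all small $b\in\R$.}
\]
The characteristic function of $\xi$ is positive, by Lemma~\ref{lem:frame}(ii). After
one more convolution with $\gamma$, the law of $\xi$ becomes an integrable kernel
whose Fourier transform has no zero. By Wiener's Tauberian theorem, the bounded
continuous function $\Delta(\cdot,b)$ vanishes on $\R$. Thus $\Delta(0,b)=0$ for
small real $b$, and $\Delta(0,1)=0$ by analyticity.
\end{proof}

\subsection{The value of the optimal error}

\begin{proof}[Proof of Theorem~\ref{thm:weak}(ii)]
By part (i) it suffices to treat the Rademacher prior, and for that prior we may
allow all tests. The argument is the known one based on signed cycles
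\cite{ALR,Janson,Banerjee,CLL}. We include it because our channels need not be
additive or symmetric.

Put $s=\sqrt{\lambda/N}$ and $x_e=x_ix_j$. At a cost $o(1)$ in total variation, we may
take the likelihood ratio to be
\[
 L=\E_x\prod_e\bigl(1+sx_e\ell(Y_e)+s^2\ell_2(Y_e)\bigr).
\]
Let $C_2=s^2\sum_e\ell_2(Y_e)$. For $j\ge3$, let $C_j$ be the sum of
$\prod_es\ell(Y_e)$ over the $j$-cycles of the complete graph. Put
$v_2=\lambda^2\E_0\ell_2^2/2$ and $v_j=\omega^j/(2j)$, so that $\sum_{j\ge2}v_j=V$.

Under $\QQ$, only complete pairings of identical edges or cycles contribute to the
limiting joint moments of the $C_j$. So any finite family of the $C_j$ converges to
independent $N(0,v_j)$ variables. Under the planted law, given $x$, split
$\ell(Y_e)$ into its mean $sFx_e+O(s^2)$ and a centered part. The terms of $C_j$ that
contain only means sum to $v_j+o(1)$. The mixed terms whose centered edges form $d\ge1$
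paths have total variance $O(N^{-d})$. The fully centered terms behave as under
$\QQ$. Also $\E[C_2\mid x]=v_2+o_\PP(1)$. So the planted limits are independent
$N(v_j,v_j)$ variables.

For two independent spikes $x,x'$,
\[
 \E_\QQ L^2=\E\prod_e\bigl(1+s^2Fx_ex'_e+s^3\E_0[\ell\ell_2](x_e+x'_e)+s^4\E_0\ell_2^2\bigr).
\]
The logarithm of the product equals
\[
 \frac\omega2\Bigl(\frac{(x\cdot x')^2}N-1\Bigr)-\frac{\omega^2}4+v_2
 +O(N^{-3/2})\Bigl(N+\Bigl(\sum_ix_i\Bigr)^2+\Bigl(\sum_ix'_i\Bigr)^2\Bigr).
\]
Rademacher sums are sub-Gaussian and $\omega<1$, so the product is uniformly
integrable and $\E_\QQ L^2\to e^V$. Put $L_K=\exp\sum_{j=2}^K(C_j-v_j/2)$. Expanding
the square and using the two limit laws gives
\[
 \lim_{R\to\infty}\lim_{N\to\infty}\E_\QQ\bigl(L-\min\{L_K,R\}\bigr)^2
 =e^V-e^{v_2+\dots+v_K},
\]
which tends to zero as $K\to\infty$. Hence $\log L$ is approximated in
$\QQ$-probability by $\log L_K$, and it converges to $N(-V/2,V)$. By Le Cam's lemmas
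the two laws are mutually contiguous, and the error of the likelihood-ratio test
tends to $\operatorname{erfc}(\sqrt{V/8})$.

It remains to compare $\mathcal T_N$ with $\sum_jC_j$. In terms of the Chebyshev
polynomials $T_j$,
\[
 \varphi_\omega(t)=\text{(affine function)}+\sum_{j\ge3}\frac{\omega^{j/2}}jT_j(t/2),
\]
and $\Tr M=0$. We use the LSS central limit theorem for Wigner matrices
\cite{LP,ChanLee}. Under $\QQ$, the variables $\Tr T_j(M/2)$ with $j\ge3$ have
variances tending to $j/2$, and the centered contribution of the terms $j>K$
converges to $N(0,\sum_{j>K}v_j)$. Expand $\omega^{j/2}\Tr T_j(M/2)/j$ over closed
walks. The simple $j$-cycles contribute $C_j$. Every other walk misses an edge of any
given $j$-cycle, so the remainder is orthogonal to $C_j$. The total and $C_j$ both
have limiting variance $v_j$, so the variance of the remainder tends to zero.

It follows that $\mathcal T_N-c_N-\log L\to0$ in $\QQ$-probability, where $c_N$ is
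$V/2$ plus the explicit centering in the LSS theorem. By contiguity the same holds
under the planted law. So the polynomial-time test
$\mathbf 1_{\{\mathcal T_N>c_N\}}$ attains the optimal error.
\end{proof}

\end{document}
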